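# Holomorphic parabolic geometries and fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the only holomorphic parabolic geometries on compact complex manifolds with finite fundamental group are the homogeneous models. In particular, these manifolds have no holomorphic affine connections. On Kähler manifolds we obtain the same classification for all holomorphic Cartan geometries.

## 1. Introduction

We will show that a compact complex manifold with a holomorphic parabolic geometry is either the model of that geometry or has infinite fundamental group. McKay [24] proved that a compact Kähler manifold with $c_1=0$ and a holomorphic parabolic geometry is covered by a torus. Without the Kähler hypothesis there need not be a torus covering, as compact quotients of $\mathrm{SL}_2(\mathbb C)$ show. The obstruction on simply connected manifolds does survive, and we prove it with neither the Kähler hypothesis nor any hypothesis on $c_1$. The geometry need not be normal, regular or flat.

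## 2. Review of the literature

McKay's theorem was extended to other Cartan geometries on Kähler manifolds with $c_1=0$ in [8, 14]. Dumitrescu and McKay [15] conjectured that every holomorphic Cartan geometry on a compact complex manifold with finite fundamental group is its model. The closest earlier results are these.

- The conjecture holds in algebraic dimension zero, for affine connections and conformal structures [15] and for geometries of algebraic type [7].
- It holds for holomorphic Riemannian metrics [4], and for projective connections on threefolds with trivial canonical bundle [5].
- If the canonical bundle is trivial, a rigid structure of affine type forces the fundamental group to be infinite when the manifold is Fujiki, a threefold, or of algebraic dimension at most one [3].
- A simply connected Fujiki manifold with a Cartan geometry of algebraic type is projective [6].
- McKay [25] classifies parabolic geometries on varieties of general type, and describes other projective varieties assuming the abundance conjecture.

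In [7] the conjecture is recorded as open for affine connections, and for projective connections and conformal structures even on projective varieties. We settle these cases, without using abundance.

Our use of Killing fields follows Nomizu [26], Gromov [19] and [14, 15]. Our flatness argument extends one in [7]. The main outside tools are theorems of Campana–Păun [12], Birkar–Cascini–Hacon–McKernan [2] and Graf–Patel [17], the last cited in its preprint version. They are stated in Section 6.

## 3. Manifolds with finite fundamental group

Manifolds, including models, are connected and of positive dimension. A *parabolic geometry* is a Cartan geometry modelled on $G/P$, with $G$ a connected complex semisimple group and $P$ a parabolic subgroup [13].

**Theorem 1.** *Every holomorphic parabolic geometry on a compact complex manifold with finite fundamental group is isomorphic to its model.*

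**Corollary 2.** *Let $M$ be a compact complex manifold with finite fundamental group. If $M$ has a holomorphic projective connection, it is a projective space. If $\dim M\ge3$ and $M$ has a holomorphic conformal structure, it is a quadric. There is no holomorphic affine connection on $M$.*

For the last statement, an affine connection induces a projective connection, and $c_1(\mathbb P^n)\neq0$.

**Theorem 3.** *Every holomorphic Cartan geometry, with any model, on a compact Kähler manifold with finite fundamental group is isomorphic to its model.*

A rational homogeneous variety has $\chi(\mathcal O)=1$, so it covers no other complex manifold. It therefore suffices to prove both theorems for simply connected manifolds.

Starting from a geometry that is not the model, we will construct a map to an orbifold of general type. We uniformize that orbifold by a bounded symmetric domain, and show that this contradicts simple connectivity.

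## 4. Semipositive sheaves

Let $M$ be compact and simply connected, with tangent bundle $T$ and cotangent bundle $\Omega$. Sheaves are coherent. Connections are holomorphic but not necessarily flat. We need a degree that does not come from a Kähler class.

Let $\mathcal C\subset\operatorname{Pic}(M)\otimes\mathbb Q$ consist of the positive rational multiples of line bundles that receive a nonzero morphism from some $T^{\otimes k}$, $k\geq 0$. This is a convex cone. By Zorn's lemma, the rational vector space
$$(\operatorname{Pic}(M)\otimes\mathbb Q)/(\mathcal C\cap-\mathcal C)$$
has a compatible total order in which $\mathcal C\ge0$. Let $\deg\mathcal G$ be the class of $\det\mathcal G$ in this space, and let $\mu=\deg/\operatorname{rank}$.

Degree is additive. It is nonnegative on effective line bundles, on torsion sheaves, and on quotients of $T^{\otimes k}$. A line bundle $L$ has degree zero exactly when, for some $m>0$, both $L^m$ and $L^{-m}$ embed in tensor powers of $\Omega$.

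Call a bundle with connection *irreducible* if it has no proper nonzero parallel subbundle. If $W,W'$ are irreducible, the Zariski closure of the holonomy of $W\oplus W'$ is connected and reductive. Its characters are determined up to torsion on its connected centre. So $W\otimes W'$ is a sum of irreducible bundles, each of slope $\mu(W)+\mu(W')$.

**Definition.** A sheaf is *semipositive* if it has a finite filtration in which each graded piece receives a generically surjective morphism from some $L\otimes W\otimes T^{\otimes k}$, with $L$ a line bundle, $W$ irreducible and $\deg L+\mu(W)\ge0$. It is *neutral* if it and its dual are semipositive.

Semipositivity passes to extensions, tensor products and targets of generically surjective morphisms.

**Lemma 4.**

1. *If $\mathcal G$ is a subsheaf of a bundle with connection, the smallest parallel subbundle containing it is filtered by quotients of sheaves $\mathcal G\otimes T^{\otimes j}$. In particular, it is semipositive if $\mathcal G$ is.*
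2. *Semipositive sheaves have nonnegative degree.*
3. *A reflexive sheaf of nonnegative degree with semipositive dual is neutral.*

*Proof.* (1) Put $\mathcal G_{-1}=0$, $\mathcal G_0=\mathcal G$ and $\mathcal G_{j+1}=\mathcal G_j+\nabla_T\mathcal G_j$. The connection induces linear surjections $(\mathcal G_j/\mathcal G_{j-1})\otimes T\to\mathcal G_{j+1}/\mathcal G_j$. The chain stops at a subsheaf preserved by the connection, which is therefore a subbundle.

(2) It suffices to treat a torsion-free quotient $\mathcal G$, of rank $r$, of $L\otimes W\otimes T^{\otimes k}$. For some irreducible summand $W'$ of $W^{\otimes r}$ there is a nonzero morphism
$$L^r\otimes(\det\mathcal G)^{-1}\otimes T^{\otimes kr}\to W'^*.$$
By (1), $-r\mu(W)=\mu(W'^*)\ge r\deg L-\deg\mathcal G$.

(3) Use $\mathcal G=(\Lambda^{r-1}\mathcal G^*)^{**}\otimes\det\mathcal G$. ∎

Let $S\subset\Omega$ be the largest semipositive subsheaf. Every morphism from a semipositive sheaf to $\Omega/S$ vanishes. By Lemma 4, $S$ is also the largest saturated subsheaf of $\Omega$ of degree zero. Under a modification of manifolds, line bundles of degree zero pull back, and reflexively push forward, to line bundles of degree zero. So modifications do not change $S$ at general points.

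## 5. Transverse geometries

Let $P$ be a connected linear algebraic group and $\mathfrak g$ an algebraic $P$-module containing $\mathfrak p$. A *transverse geometry* is a holomorphic principal $P$-bundle $E\to M$ with an equivariant holomorphic $\mathfrak g$-valued 1-form $\omega$. We require that $\omega$ is pointwise surjective and reproduces the generators of the action, and that $\iota_vd\omega=0$ for $v\in\ker\omega$.

Then $\ker\omega$ is integrable and projects isomorphically to a foliation $\mathcal F$ of $M$. On local leaf spaces of $\ker\omega$, the form $\omega$ is a coframing, with dual vector fields $D_\xi$, $\xi\in\mathfrak g$.

A *natural bundle* is one associated to an algebraic $P$-module. Examples are $\mathcal A=E\times_P\mathfrak g$ and its quotient $Q=T/\mathcal F$. A section is *basic* if, as a function on $E$, it is constant along $\ker\omega$. The derivative $Du$ of a basic section is again a basic section of a natural bundle.

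**Lemma 5.** *Let $M$ be simply connected, not necessarily compact. Let $\mathcal R$ be a family of basic sections, closed under $D$ and containing the structure functions of $\omega$. The local vector fields on leaf spaces that preserve $\omega$ and annihilate $\mathcal R$ extend to global sections of $\mathcal A$. The space $\mathfrak a$ of these sections evaluates isomorphically onto*
$$\mathcal K_e=\{\xi: D_\xi u(e)=0\text{ for all }u\in\mathcal R\}.$$

*Proof.* On a local leaf space, define a connection by $\nabla'_{D_\xi}Y=[D_\xi,Y]$. It preserves the span of $d\mathcal R$, so $\mathcal K$ is a parallel subbundle. If $[D_i,D_j]=\sum c_{ij}^kD_k$, its curvature sends $Y$ to $-\sum(Yc_{ij}^k)D_k$, which vanishes on $\mathcal K$. Thus $\mathcal K$ descends to a flat subbundle of $\mathcal A$, whose parallel sections are the stated fields. It has no monodromy. ∎

**Lemma 6.** *Suppose also that $M$ is compact and that all global sections of natural bundles are basic. Let $\mathcal R$ consist of all of them. Then $\mathfrak a$ is abelian. Moreover, some line subsheaf $L$ of a natural bundle has nonzero sections such that the differentials of their ratios have common kernel $\mathcal F+\mathfrak a$ at a general point.*

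*Proof.* For $X,Y\in\mathfrak a$ we have $\omega([X,Y])=X\omega(Y)=0$, since $\omega(Y)\in\mathcal R$.

Choose an equivariant map $s$ from $E$ to a $P$-module, with $\ker ds=\omega^{-1}\mathcal K$ generically. Let $Y$ be the Zariski closure of its image. By Rosenlicht's theorem, finitely many rational invariants $h$ on $Y$ cut out the tangent spaces of the general orbits. The functions $h\circ s$ descend to $M$ and have the required common kernel.

Choose a nonzero finite dimensional submodule $U$ in the ideal of denominators of $h$. Then $u\mapsto u\circ s$ and $u\mapsto(hu)\circ s$ are sections of $E\times_PU^*$ with ratio $h\circ s$. They lie in a line subsheaf. Let $L$ be the tensor product of these line subsheaves. ∎

A *transverse parabolic geometry* is the case where $P$ is parabolic in a semisimple group $G$. The Killing form identifies $Q^*$ with $E\times_P\mathfrak p^\perp\subset\mathcal A$. The bundle $E_G=E\times_PG$ has a connection. The reduction $E$ is an equivariant map $\phi:E_G\to G/P$, submersive along horizontal spaces. For a basic section $s$ of $\mathcal A$,
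$$\nabla_vs=D_\xi s+[\xi,s]\tag{1}$$
whenever $\xi\in\mathcal A$ and $v\in T$ have the same image in $Q$.

**Lemma 7.** *In a transverse parabolic geometry, each connection $h$ on $\det Q$ at a point $x$, extending the Bott connection, determines a Hessian $\operatorname{Hess}^hu\in\operatorname{Sym}^2Q_x^*$ for local first integrals $u$ of $\mathcal F$. It is holomorphic in $(x,h)$ and polynomial of bounded degree in $h$. It is the ordinary Hessian when $du(x)=0$.*

*Proof.* This is the pointwise form of the reduction in [24]. Let $h_0$, central in a Levi subalgebra, be dual to the character of $\mathfrak p$ on $\det(\mathfrak g/\mathfrak p)$. The connections in question have connection forms $\langle h,\omega\rangle$ with $h\in h_0+\mathfrak p^\perp$.

By [24, §4], $\operatorname{ad}h_0$ is invertible on $\mathfrak p^\perp$. Hence $h=\operatorname{Ad}(p)h_0$ for a unique $p\in\exp\mathfrak p^\perp$, which is polynomial in $h$. Lift $v\in Q_x$ to $\xi\in\operatorname{Ad}(p)\mathfrak g_-$, where $\mathfrak g_-$ is the opposite nilradical. Put $\operatorname{Hess}^hu(v,v)=D_\xi D_\xi u$. ∎

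## 6. Orbifolds of general type

Consider projective pairs $(Z,\Delta)$ of dimension $d$, with $\Delta=\sum(1-1/m_C)C$ and integers $m_C\geq1$. An *orbifold tensor* is a rational tensor that is holomorphic in the coordinates $(w_1^{1/m_C},w_2,\dots,w_d)$ at the general point of each prime divisor $C=\{w_1=0\}$. It has *type $(k,l)$* if it has $k$ contravariant and $l$ covariant indices. We use two results.

**(A)** [12, Theorem 7.11], [2]. Suppose that $Z'$ is smooth, that $\Delta'$ has simple normal crossing support, and that there is a nonzero covariant orbifold tensor with values in the dual of an ample line bundle. Then $K_{Z'}+\Delta'$ is big. Its multiples define a birational contraction to a klt pair $(Z,\Delta)$, the canonical model, with $K_Z+\Delta$ ample.

**(B)** [17, Theorem 1.2]. Let $(Z,\Delta)$ be klt with $K_Z+\Delta$ ample. It is an orbifold outside codimension three. Let $\mathfrak s_{-1}\oplus\mathfrak s_0\oplus\mathfrak s_1$ be the graded complex Lie algebra $\mathfrak s$ of a bounded symmetric domain $\mathbb D$. Suppose that the tangent bundle of the orbifold locus reduces to the connected subgroup of $\mathrm{GL}(\mathfrak s_{-1})$ with Lie algebra $\mathfrak s_0$. Suppose also that the bundle associated to $\mathfrak s$ satisfies $c_2\cdot(K_Z+\Delta)^{d-2}=0$. Then $(Z,\Delta)$ is an orbifold quotient $\mathbb D/\Gamma$. For $d=1$ this is classical uniformization.

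For $\Delta=0$, the parallelism in the next lemma is in [18]. The proof follows the method of Guenancia [20].

**Lemma 8.** *Let $(Z,\Delta)$ be klt with $K_Z+\Delta$ ample. Orbifold tensors of type $(k,l)$ vanish if $k>l$. On a dense Zariski open set there is a Kähler metric $\eta$, with $\operatorname{Ric}\eta=-\eta$, for which those of type $(k,k)$ are parallel.*

*Proof.* Take a log resolution $\pi$ and give its exceptional divisors large multiplicities. We get a compact Kähler orbifold with canonical class $\pi^*(K_Z+\Delta)+F_0$, where $F_0$ is effective and exceptional. Let $\alpha$ be a Kähler form and let $\chi\ge0$ represent $\pi^*(K_Z+\Delta)$. Kodaira's lemma gives $\psi\le0$ with $\chi+dd^c\psi\ge c\alpha$, $c>0$. It is smooth off a divisor $\Sigma$ containing the exceptional locus, and tends to $-\infty$ along $\Sigma$.

For an effective exceptional $\mathbb Q$-divisor $F$, let $s$ define a multiple $mF$, and choose a smooth metric on $\mathcal O(mF)$ with curvature $m\theta$. Put
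$$\psi_F=\tfrac1m\log(|s|^2+\varepsilon),\qquad\Theta_F=\theta+dd^c\psi_F\ge-C\rho\,\alpha,\qquad\rho=\frac{\varepsilon}{|s|^2+\varepsilon}.$$
For a suitable fixed volume form $dV$, the orbifold Aubin–Yau theorem gives $\eta_\varepsilon=\chi+\varepsilon\alpha+dd^c\varphi$ with
$$\eta_\varepsilon^d=e^{\varphi+\psi_{F_0}}dV,\qquad \operatorname{Ric}\eta_\varepsilon=-\eta_\varepsilon+\varepsilon\alpha-\Theta_{F_0}.$$

The volumes are bounded, so compactness of normalized quasi-plurisubharmonic functions gives $\varphi\le C$. At a minimum of $\varphi-\delta\psi$ we have $\eta_\varepsilon\ge\delta c\alpha$, which gives $\varphi\ge\delta\psi-C_\delta$ everywhere. The usual Laplacian estimate with barrier $\psi$ and the Evans–Krylov theorem now apply. A subsequence converges smoothly off $\Sigma$ to a Kähler–Einstein metric $\eta$.

The set $U=\{\varphi<2\delta\psi+A\}$ lies in a compact set disjoint from $\Sigma$ and independent of $\varepsilon$. It contains $\{2\delta\psi+A>C\}$. The comparison principle gives
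$$\int_U\alpha\wedge\eta_\varepsilon^{d-1}\ge(1-2\delta)^{d-1}\int_U\alpha\wedge\chi^{d-1}.$$
Taking $\delta$ small and then $A$ large shows that $\alpha\wedge\eta_\varepsilon^{d-1}$ loses no mass to $\Sigma$. Hence $\int\rho\,\alpha\wedge\eta_\varepsilon^{d-1}\to0$. Also $\int\Theta_F\wedge\eta_\varepsilon^{d-1}\to0$, since $F$ is exceptional. So $\Theta_F$ and $\varepsilon\alpha$ tend to zero in $L^1(\eta_\varepsilon)$.

An orbifold tensor $t$ becomes holomorphic after twisting by some exceptional $\mathcal O(F)$. Use the metric of curvature $\Theta_F$ on this twist. The Bochner formula gives
$$\Delta_{\eta_\varepsilon}\log(1+|t|^2)\ge\frac{|\nabla t|^2}{(1+|t|^2)^2}+(k-l)\frac{|t|^2}{1+|t|^2}-C\big(|\varepsilon\alpha|+|\Theta_{F_0}|+|\Theta_F|\big).$$
Integrate, and apply Fatou's lemma. ∎

## 7. Proof of Theorem 1

Suppose that $M$ is compact and simply connected, with a parabolic geometry that is not isomorphic to its model.

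### 7.1. Reduction to a neutral geometry

**Proposition 9.** *Some smooth modification of $M$ has a transverse parabolic geometry with $Q^*=S\ne0$, all of whose natural bundles are neutral.*

*Proof.* Let $H\subset G$ be the Zariski closure of the holonomy of $E_G$; it is connected. We identify $H$-modules with their associated bundles.

By the Ambrose–Singer theorem, the holonomy algebra is the parallel subbundle generated by the curvature $\Lambda^2T\to\mathcal A$. So it is semipositive. It contains $[\mathfrak h,\mathfrak h]$, so $\mathfrak h$ is semipositive too. Let $\mathfrak u$ be the Lie algebra of the unipotent radical, and $r=\dim\mathfrak h/\mathfrak u$. Since $\det(\mathfrak h/\mathfrak u)$ is trivial, $\mathfrak u$ is a quotient of $\Lambda^{r+1}\mathfrak h$. Thus the irreducible summands of $\mathfrak u/[\mathfrak u,\mathfrak u]$ have nonnegative slope.

The slope of an irreducible $H$-module is a linear function of its weight under the connected centre of a Levi subgroup. Decompose
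$$\mathfrak g=\mathfrak g_{<0}\oplus\mathfrak g_0\oplus\mathfrak g_{>0}$$
by the sign of this function. By the last paragraph, $H$ lies in the parabolic subgroup $R$ with Lie algebra $\mathfrak g_{\ge0}$. We get a reduction $E_R$ preserved by the connection, and parallel subbundles $\mathcal A_{>0}\subset\mathcal A_{\ge0}$ with neutral quotient $\mathcal A_0$. All modules for the adjoint group $G'$ of $\mathfrak g_0$ give neutral bundles too.

The curvature, projected to $\mathcal A_0$, gives a morphism $\mathcal A_0^*\otimes T\to\Omega$. So it lies in $\Lambda^2S\otimes\mathcal A_0$ at general points. If $S=0$, it follows that $H$ is unipotent. But then the decomposition is trivial, so $\mathcal A_0=\mathcal A$ and the geometry is flat. Its developing map is then an isomorphism to the model. Therefore $S\ne0$.

The composition factors of $\mathcal A/\mathcal A_{\ge0}$ have negative slope, so $S\subset\mathcal A_{\ge0}$ by Lemma 4. Since $\phi:E_R\to G/P$ is a submersion, it sends general points to the open $R$-orbit. At such points $\mathfrak p+\mathcal A_{\ge0}=\mathcal A$, or dually $\Omega\cap\mathcal A_{>0}=0$. So $S$ injects into $\mathcal A_0$.

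Its saturation $\bar S$ has degree zero, so $\bar S$ and $(\mathcal A_0/\bar S)^*$ are semipositive. The second fundamental form $\bar S\otimes(\mathcal A_0/\bar S)^*\to\Omega$ therefore lands in $S$. Hence $\bar S$ is parallel along the annihilator $S^\perp\subset T$.

At a general point take $s\in S$, $y\in\mathfrak p\cap\mathcal A_{\ge0}$, and $\xi\in\mathcal A$ lifting a vector of $S^\perp$. By (1), $[\xi,s]\in\Omega+\mathcal A_{>0}$, so
$$\langle\xi,[s,y]\rangle=\langle[\xi,s],y\rangle=0.$$
Thus $[s,y]\in S$. The image of $\mathfrak p\cap\mathcal A_{\ge0}$ in $\mathcal A_0$ is a parabolic subalgebra, and we have shown that $\bar S$ is a submodule of its nilradical. There are finitely many such submodules, so one type $\mathfrak b$ occurs generically. Its normalizer $P'\subset G'$ is parabolic, and $\mathfrak b$ lies in the nilradical of $\mathfrak p'$.

This construction maps the open $R$-orbit in $G/P$ equivariantly to $G'/P'$. Resolve its graph equivariantly, obtaining $G/P\leftarrow X\to G'/P'$. The second map is a submersion because $R$ is transitive on its target. Since $\phi$ is a submersion,
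$$\hat M=(E_R\times_{G/P}X)/R$$
is a smooth modification of $M$, and so is simply connected. On $\hat M$ the induced $G'$-bundle has a $P'$-reduction, submersive along horizontal spaces.

Work on $\hat M$. Each dominant character of $P'$ gives a line subbundle of a $G'$-module, hence of degree at most zero. The character $\det\mathfrak b$ is a strictly positive combination of the fundamental weights belonging to $P'$. Its bundle contains the pullback of $\det S$, so has nonnegative degree. Therefore all characters of $P'$ have degree zero.

Every irreducible $P'$-module embeds in a $G'$-module after twisting by a character. So all bundles associated to $P'$-modules are neutral. In particular $(\mathfrak g'/\mathfrak p')^*$ gives a subbundle of $\Omega$ contained in $S$. Its rank is at least $\dim\mathfrak b=\operatorname{rank}S$, so it equals $S$. The curvature lies in $\Lambda^2S$, so we have a transverse geometry. ∎

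Rename this manifold $M$ and its model $G/P$. The derivative along $\mathcal F$ of a section of a natural bundle $W$ is a morphism $W^*\to\Omega/S$, so it vanishes. Lemma 6 therefore applies. Let $V\subset Q$ be the saturation of the span of $\mathfrak a$, and let $N^*\subset S$ be its annihilator, of rank $d$.

### 7.2. The quotient

**Proposition 10.** *We have $d>0$. There are a klt pair $(Z,\Delta)$ of dimension $d$, with $K_Z+\Delta$ ample, and a dominant meromorphic map $f:M\dashrightarrow Z$ such that:*

1. *$f$ restricts to a proper submersion $M^0\to Z^0$ of dense Zariski open sets, with connected fibres and with $\ker df=\mathcal F+\mathfrak a$ at every point;*
2. *each prime divisor $C\subset Z$ is dominated by a prime divisor of $M$ of multiplicity $m_C$;*
3. *a positive power of $\det Q$ has a meromorphic section $\sigma$ with no zeros or poles in $M^0$.*

*Proof.* If $\deg L=0$, a positive power $L^m$ embeds in some $\Omega^{\otimes k}$. Its contractions $L^m\otimes T^{\otimes(k-1)}\to\Omega$ land in $S$, so $L^m\subset S^{\otimes k}$. Since $S/N^*\subset\mathfrak a^*\otimes\mathcal O$, filtering $S^{\otimes k}$ gives
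$$L^m\hookrightarrow\big((N^*)^{\otimes j}\big)^{**}\quad\text{for some }j\ge0.\tag{2}$$

Suppose $d=0$. Then a power of $\det Q$ embeds in $\mathcal O$, so nonzero sections of $\det Q$ have no zeros. Hence some elements of $\mathfrak a$ frame $Q$. They commute, so the dual holomorphic 1-forms are closed. This is impossible on a compact simply connected manifold.

Now take $L$ from Lemma 6. It is effective and lies in a neutral bundle, so has degree zero. Resolve the map given by its chosen sections, take the Stein factorization, and flatten, as in [11, §1]. We obtain a smooth modification $p:M'\to M$ and a fibration $f':M'\to Z'$ onto a projective manifold. Every divisor that $f'$ maps into codimension two is $p$-exceptional.

Let $m_C$ be the least multiplicity of the divisors of $M'$ dominating $C\subset Z'$. We can arrange that the resulting $\Delta'$ has simple normal crossing support. For an ample $A$ on $Z'$, the bundle $f'^*A$ embeds in a power of $p^*L$. By (2) we get a covariant tensor with values in $A^{-1}$, which descends to $Z'$ because the fibres are compact and connected. At a general point of a divisor of multiplicity $m_C$, the map $f'$ is a submersion to the orbifold chart. So this is an orbifold tensor. By (A) we have a canonical model $(Z,\Delta)$ and a map $f$.

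Sections of $m(K_{Z'}+\Delta')$ give holomorphic sections of $(\Omega^d_M)^{\otimes m}$, by Hartogs's theorem. Their pullbacks to $M'$ have no common zero on a general fibre of $f'$. So the image of that fibre in $M$ misses the indeterminacy locus of $f$. This gives the proper submersion $M^0\to Z^0$. We take $Z^0$ smooth and disjoint from $\Delta$.

Suppose that statement 2 fails for $C$, which we identify with its strict transform in $Z'$. All divisors of $M$ dominating $C$ then have multiplicity greater than $m_C$. So, for small rational $\varepsilon>0$, sections of $m(K_{Z'}+\Delta'+\varepsilon C)$ give holomorphic tensors on $M$, hence on $M'$. They must therefore all vanish along $C$. But $C$ is not contracted in the canonical model, so $K_{Z'}+\Delta'$ is $\mathbb Q$-linearly equivalent to an ample divisor plus an effective divisor not containing $C$. Adding $\varepsilon C$ to the ample part gives a contradiction.

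Finally let $L$ be any line bundle of degree zero. Apply (2) to $L$ and $L^{-1}$, and contract with rational tensors on $Z$. After shrinking $Z^0$, we get nonzero meromorphic sections of $L^{m}$ and $L^{-m}$ that are holomorphic on $M^0$. Their product is constant on fibres, so after shrinking again neither vanishes on $M^0$.

Taking $L=\det Q$ gives statement 3. Taking $L=\det V$ shows that a top wedge of elements of $\mathfrak a$ vanishes either identically or nowhere on each fibre. One more shrinking completes statement 1. ∎

Let $D$ be a prime divisor outside $M^0$. It does not dominate $Z$, so some rational function on $Z$ has nonzero order along it. Hence a positive power of $\sigma$, times a function from $Z$, is a unit at the general point of $D$. The partial connection along $\ker df$ that makes $\sigma$ parallel therefore extends across that point. Along $\mathcal F$ it is the Bott connection, since $\Omega/S$ has no sections.

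Let $M^*\supset M^0$ be the complement of an analytic set of codimension at least two, on which $V$ is a subbundle and this partial connection is holomorphic. It is simply connected. Put $N=Q/V$ on $M^*$. By Proposition 10, *holomorphic tensors of $N$ on $M^*$ descend to orbifold tensors on $Z$*. So Lemma 8 applies to them.

### 7.3. Fibres over divisors

**Lemma 11.** *Each prime divisor $C\subset Z$ is dominated by only one prime divisor of $M$.*

*Proof.* Consider a word in endomorphisms of $\mathcal A$ from $\operatorname{ad}\mathfrak a$ and $\operatorname{ad}N^*$, with $j\ge1$ letters of the second kind. Its trace is a tensor of type $(j,0)$, so vanishes. In the Lie algebra generated by $\mathfrak a_x$ and $N_x^*$, the ideal $\mathfrak n_x$ generated by $N_x^*$ therefore consists of nilpotent elements.

By Borel–Tits [10], there is a canonical parabolic subalgebra $\mathfrak r_x$ that contains the normalizer of $\mathfrak n_x$ and has $\mathfrak n_x$ in its nilradical. It contains $\mathfrak a_x$ and is orthogonal to $N_x^*$. So for $x\in M^0$ it projects onto $V_x$.

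Let $F$ be a fibre in $M^0$. The operators $D_X$, $X\in\mathfrak a$, annihilate $\mathfrak a$ and the differentials of functions on $Z$. By (1), $\mathfrak n$ is parallel along $F$, and hence so is $\mathfrak r$. We get a reduction $E_F\subset E_G|_F$ to a standard parabolic subgroup $R$, preserved by the connection along $F$.

All $R$-orbits in $\phi(E_F)$ have dimension $\operatorname{rank}V$. By connectedness, $\phi(E_F)$ is a single orbit $O$. On $Y=\phi^{-1}(O)/R$, the horizontal vectors that $\phi$ sends into $TO$ form a holomorphic distribution of rank $\dim F$. The lift $\tilde F=E_F/R$ is a compact integral manifold of it.

Take a general point $c\in C$, and fibres $F_n$ over points of $Z^0$ tending to $c$. Pass to a subsequence with the same $R$ and $O$, such that $\tilde F_n$ converges to a compact connected set $\tilde F_\infty\subset E_G/R$.

We claim that $\tilde F_\infty\subset Y$. Otherwise there are points $y_n\in E_{F_n}$ converging to $y$, with $\phi(y)\in\bar O\setminus O$. Resolve the singularities of $\bar O$ and pass to a subsequence converging in the resolution. Coordinate segments give paths of length tending to zero that start at $\phi(y_n)$ and stay in $O$ until their endpoints, which lie outside $O$.

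Lift these paths from $y_n$, using a smooth horizontal complement to $\ker d\phi$. For large $n$ the whole path lifts. While the path is in $O$, its lift is tangent to the closed submanifold $E_{F_n}$ and so stays in it. The endpoint then lies in $E_{F_n}$, contradicting $\phi(E_{F_n})=O$. This proves the claim.

Passing to the limit, each $y\in\tilde F_\infty$ lies on an integral ball of dimension $\dim F$ inside $\tilde F_\infty$. Its germ is unique, and locally it varies continuously with $y$. The ball embeds in the analytic set $p(f'^{-1}(c))$, which has dimension at most $\dim F$. So it lies in exactly one irreducible component. The points $y$ belonging to a given component form a closed set. By connectedness, only one component occurs.

Now let $D$ dominate $C$. As $c$ is general, there is a point of $D$ over $c$, on no other divisor dominating $C$, near which $f=(z_1^e,z_2,\dots,z_d)$. The local fibre there is a limit of the $F_n$. So our component lies in $D$ and in no other divisor dominating $C$. ∎

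### 7.4. Uniformization

Fix a general $x\in M^0$. Let $J\subset\mathrm{GL}(N_x)$ be the stabilizer of all holomorphic tensors on $M^*$ of types $(k,k)$. It is the stabilizer of a finite tuple $t$ of them. It contains the restricted holonomy group of the metric $\eta$ of Lemma 8. Since $\operatorname{Ric}\eta=-\eta$, that group contains the unit scalars on each local de Rham factor.

The moment map of $t(x)$ commutes with the holonomy, so it is scalar on each factor. It is also orthogonal to such endomorphisms, because they annihilate $t(x)$. So it vanishes. By the Kempf–Ness theorem, the orbit of $t(x)$ is closed and $J$ is reductive.

Being generically parallel, $t$ takes values in this orbit on all of $M^*$, and defines a $J$-structure. This reduces to the identity component of $J$, as $M^*$ is simply connected. Tensors invariant under that component are therefore global, so $J$ is connected.

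Write $N=\bigoplus N_i$ with $N_i$ irreducible under $J$. The projections are parallel, so each $N_i$ is a sum of de Rham factors. Thus $J$ contains the scalars on each $N_i$, and global endomorphisms of $N$ are scalar on each $N_i$. Each $N_i^*$ is the conormal bundle of a foliation.

Let $\mathfrak j_i\subset\mathfrak{gl}(N_i)$ be the image of the Lie algebra of $J$. The curvature of $\eta$ gives elements $(u,v)\mapsto R^\eta(u,\bar w)v$ of the first prolongation $\mathfrak j_i^{(1)}$, with nonzero trace. The irreducible linear Lie algebras containing the scalars and having nonzero prolongation were classified by Cartan and Kobayashi–Nagano [22]. They are:

- $\mathfrak{gl}(N_i)$;
- the algebra $\mathfrak s_0$ of an irreducible bounded symmetric domain of rank at least two, with prolongation $\mathfrak s_1$;
- the conformal symplectic algebra in dimension at least four.

The last has trace-free prolongation, so it does not occur here.

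**Lemma 12.** *If $\mathfrak j_i=\mathfrak{gl}(N_i)$, there is a holomorphic projective class of torsion-free connections on $N_i$ over $M^*$.*

Here a connection on a normal bundle is torsion-free if the projection from the tangent bundle is covariantly closed. We do not yet claim that the class is constant along leaves.

*Proof.* Let $\mathcal W$ be the affine bundle of connections on $\det Q$ that extend our partial connection. It is modelled on $N^*$. Apply Lemma 7 with $h\in\mathcal W$, to local functions $u$ with $du\in N^*$.

For $X\in\mathfrak a$, the covector $\operatorname{Hess}^hu(X,\cdot)$ depends only on $du(x)$. Evaluating it on $Y\in\mathfrak a$ gives a polynomial map $\mathcal W\to N$. If this had degree $j\ge0$, its leading term would be a nonzero tensor of type $(j+1,0)$. So it vanishes. Therefore
$$\operatorname{Hess}^hu(X,\cdot)=du\circ\Phi_X(h),\qquad\Phi_X(h)\in\operatorname{End}N.$$
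A leading term of $\Phi_X$ of degree $j\ge1$ would have type $(j+1,1)$. So $\Phi_X$ is independent of $h$, and is scalar on $N_i$.

Choose a splitting $\gamma:N_x\to Q_x$. The expressions $\operatorname{Hess}^hu(\gamma v,\gamma w)$, for $du\in N_i^*$ and $v,w\in N_i$, define a torsion-free connection on $N_i$ at $x$. Because the $\Phi_X$ are scalar on $N_i$, its projective class is independent of $\gamma$. This holds on $M^0$, hence on $M^*$.

We thus have a polynomial map from $\mathcal W$ to the affine bundle of projective classes. That bundle is modelled on the trace-free part $B_i$ of $\operatorname{Sym}^2N_i^*\otimes N_i$. A leading term of degree $j\ge2$ has type $(j+1,2)$, so vanishes. A leading term of degree one is a $J$-equivariant map $N^*\to B_i$. This vanishes too, since $B_i$ is zero or irreducible and is isomorphic to no $N_k^*$. So the class is independent of $h$. ∎

These projective classes are constant on the compact fibres of $f$. By Proposition 10 and Hartogs's theorem, they and the $J$-structure descend to the whole orbifold locus of $(Z,\Delta)$.

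For each $i$ we now have a graded simple Lie algebra $\mathfrak s$ with $\mathfrak s_0=\mathfrak j_i$; in the general linear case we take that of the ball. We also have a distinguished class of local holomorphic connections on $N_i$. In the general linear case it is the class of Lemma 12. In the other case it consists of the torsion-free connections preserving the structure. These exist because their holomorphic obstruction vanishes wherever $\eta$ is defined.

In both cases, two connections in the class differ by $v\mapsto[v,e]$ with $e\in\mathfrak s_1$. So the Atiyah class has a cocycle of this form. For $v,w\in\mathfrak s_{-1}$ and $e,e'\in\mathfrak s_1$, the expression
$$\langle[v,e],[w,e']\rangle=\langle[[v,e],w],e'\rangle$$
is symmetric in $v,w$. Hence, as in Kobayashi–Ochiai [23], the bundle associated to $\mathfrak s$ has $\mathrm{ch}_2=0$ in $H^2(\Omega^2)$. It also has $c_1=0$. Restricting to a general complete intersection surface gives the equality required in (B). We conclude that
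$$(Z,\Delta)=\mathbb D/\Gamma.$$

By the Bochner formula on this compact orbifold, $t$ is parallel for the symmetric Kähler–Einstein metric $g$. So the $N_i$ come from a product decomposition $\mathbb D=\prod\mathbb D_i$.

### 7.5. The contradiction

**Case 1: some $N_i$ has rank $n\ge2$.** Suppose first that $\mathfrak j_i=\mathfrak{gl}(N_i)$. We show that our projective class is that of $g$; compare [21].

The difference of the two classes is a smooth section $\beta$ of $B_i$. Up to sign, $\bar\partial\beta$ is the trace-free curvature of $\mathbb D_i$. This is parallel, hence harmonic, hence zero. So $\beta$ is holomorphic, and on $N_i$
$$R^g(u,\bar v)w=c\big(g(u,\bar v)w+g(w,\bar v)u\big),\qquad c<0.$$
Take the divergence of $\beta$ along $N_i$ in its upper index. Commuting derivatives gives $\nabla_{\bar v}\operatorname{div}\beta=-(n-1)c\,g(\beta,\bar v)$. Integration by parts gives
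$$\|\operatorname{div}\beta\|^2=(n-1)c\,\|\beta\|^2,$$
so $\beta=0$.

For either type of $\mathfrak j_i$, the structure on $N_i$ over $M^0$ is now locally pulled back from a homogeneous structure on $\mathbb D_i$. By continuity, it is constant on all of $M^*$ along the foliation with conormal bundle $N_i^*$. Its normal Cartan connection [13, §4.1] is a transverse parabolic geometry on $M^*$.

Apply Lemma 5, with $\mathcal R$ consisting of the structure functions and their derivatives. The infinitesimal transvections of $\mathbb D_i$ extend to nonzero holomorphic sections of $N_i$ on $M^*$. This contradicts Lemma 8.

**Case 2: all $N_i$ have rank one.** Then $\mathbb D$ is a polydisc, and $f$ lifts over $M^0$ to a multivalued map $(u_1,\dots,u_d)$. Let $D$ be a prime divisor outside $M^0$. Near its general point, $f$ is holomorphic and there are functions $z_i$ with $dz_i$ spanning $N_i^*$. Each $u_i$ is locally a nonconstant function of $z_i$.

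If $z_i$ is not constant on $D$, a small loop around $D$ can be drawn in a level set of $z_i$. Then $u_i$ has no monodromy around $D$.

Suppose instead that $D=\{z_1=0\}$. Then $u_2,\dots,u_d$ are single-valued and bounded. Also $u_1$ is a bounded function of a root of $z_1$, since stabilizers in $\Gamma$ are finite. So $D$ dominates a divisor $C\subset Z$. By Lemma 11 and Proposition 10, its multiplicity is $m_C$. Hence $f$ lifts to the orbifold chart, and again there is no monodromy.

As $M$ is simply connected, loops around these divisors normally generate $\pi_1(M^0)$. So $u_1$ is a nonconstant bounded holomorphic function on $M^0$. It extends to the compact manifold $M$, a contradiction. Theorem 1 is proved. ∎

## 8. Cartan geometries on Kähler manifolds

*Proof of Theorem 3.* By [9, Theorem 2], a holomorphic Cartan geometry on a compact Kähler manifold is lifted, along a bundle of rational homogeneous varieties, from one on a compact Kähler base without rational curves. If the base is a point, the geometry is the model. So it suffices to rule out a geometry, modelled on some $G/H$, on a simply connected compact Kähler manifold $M$ of dimension $n>0$ without rational curves. We can assume that $H$ is connected.

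Let $\Gamma$ be the identity component of $\operatorname{Aut}\mathfrak g$, and $\bar H$ the identity component of the stabilizer of $\mathfrak h$ in $\Gamma$. The bundle $E\times_H\Gamma$ has a holomorphic connection. On $E\times_H\bar H$, the Cartan connection extends to a coframing with values in $(\mathfrak g\oplus\bar{\mathfrak h})/\mathfrak h$. Lemma 6 applies to this coframing, with $\mathcal F=0$.

Since $M$ has trivial Albanese torus and no rational curves, it has no nonzero holomorphic vector fields [16]. So the line bundle $L$ of Lemma 6 is big. Hence $M$ is projective, and $K_M$ is nef by Mori's theorem.

Embed $\bar H$ in $\Gamma\times\mathbb C^*$ using the character $\det(\mathfrak g/\mathfrak h)$. It becomes the identity component of the stabilizer of a vector. By [1], every $\bar H$-module then embeds in a $\Gamma\times\mathbb C^*$-module. So $L\otimes K_M^{-j}$ embeds in a bundle with connection, for some integer $j$.

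Let $W$, of rank $r$, be the parallel subbundle it generates. Taking determinants in Lemma 4(1) shows that $L^r\otimes K_M^{-jr}\otimes(\det W)^{-1}$ embeds in a tensor power of $\Omega$. Here $\det W$ is numerically trivial. Multiplying by $K_M^{jr}$ if $j>0$, we find a big line bundle in a tensor power of $\Omega$. By (A), $K_M$ is big, so $c_1(M)^n\ne0$.

Let $P\subset\Gamma$ be minimal among parabolic subgroups containing $\bar H$. The image of $\bar H$ in the Levi quotient of $P$ lies in no proper parabolic subgroup. By [10] it is reductive, and its connected centre is central. So a power of each character of $\bar H$ extends to $P$.

The connection preserves the $P$-reduction along the subbundle $\mathcal D\subset T$ associated to $\operatorname{ad}^{-1}(\mathfrak p)/\mathfrak h$. Thus $K_M$ has a holomorphic partial connection along $\mathcal D$, and $c_1(M)$ comes from $H^1(M,\mathcal D^\perp)$. Since $c_1(M)^n\ne0$, we have $\mathcal D=0$.

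Now $\operatorname{ad}\mathfrak g$ is an ideal in the Lie algebra of $\Gamma$. Its image in the semisimple quotient is a sum $\mathfrak g_1$ of simple factors, and $\mathfrak p$ projects to a parabolic subalgebra $\mathfrak p_1\subset\mathfrak g_1$. The equation $\mathcal D=0$ says that $\mathfrak g/\mathfrak h\to\mathfrak g_1/\mathfrak p_1$ is an isomorphism. So $M$ has a parabolic geometry. By Theorem 1 it is a rational homogeneous variety, and so contains rational curves, a contradiction. ∎

## 9. Conclusion

The conjecture of Dumitrescu and McKay holds for parabolic geometries and affine connections on all compact complex manifolds, and for all models on compact Kähler manifolds.

We have not proved it for arbitrary models on manifolds that are not Kähler. The passage to a parabolic model in Section 8 uses Mori theory to make the canonical bundle nef. We do not know a substitute for that step on the quotients constructed in Section 7.
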